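\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cz}{\mathbb C}
\newcommand{\Qz}{\mathbb Q}
\newcommand{\Rz}{\mathbb R}
\newcommand{\Tz}{\mathbb T}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\act}{\curvearrowright}
\newcommand{\Heis}{\mathrm{Heis}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title[Rigidity for partial systems with arbitrary stabilizers]{Diagonal-preserving isomorphisms for partial systems with arbitrary stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

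\begin{document}

\begin{abstract}
We show that for every partial dynamical system, the reduced crossed product together with its diagonal determines the transformation groupoid up to a torsion-free abelianization of the essential stabilizers. The groupoid itself can be lost even when the space is a point and the groups are torsion-free and metabelian: the orientation-preserving $ax+b$-groups of real number fields all have the same C*-algebra. We also prove that among elementary amenable groups, groups containing a non-abelian free group, and linear groups, the torsion-free abelian ones are the only groups whose subgroups can be allowed as isotropy in a reconstruction theorem for \'etale groupoids.
\end{abstract}

\maketitle

\section{Introduction}

For topologically free partial systems $G \act X$ and $H \act Y$, Li proved in \cite[Theorem~2.7]{Li} that the following are equivalent:
\begin{enumerate}
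\item[(i)] the systems are continuously orbit equivalent,
\item[(ii)] the topological groupoids $G \ltimes X$ and $H \ltimes Y$ are isomorphic,
\item[(iii)] some isomorphism $C_0(X) \rtimes_r G \cong C_0(Y) \rtimes_r H$ maps $C_0(X)$ onto $C_0(Y)$.
\end{enumerate}
Condition (ii) always implies (i) and (iii), and actions on a point show that (i) does not imply (ii) in general. The interesting question is how much of the implication (iii) $\Rightarrow$ (ii) survives without freeness. The best result we know is due to Carlsen, Ruiz, Sims and Tomforde \cite[Theorem~3.3]{CRST}. They prove it for Hausdorff \'etale groupoids, provided that the interior of the isotropy is torsion-free and abelian (see also \cite{dCK} for partial systems). The two groups of order four show that torsion is an obstruction. We study what happens when the stabilizers are not abelian.

For arbitrary partial systems, we show that (iii) implies $(G \ltimes X)^\flat \cong (H \ltimes Y)^\flat$ (Theorem~\ref{main}). In this quotient, an amenable essential stabilizer is replaced by its largest torsion-free abelian quotient, and a non-amenable one by the trivial group. Under the hypotheses of \cite{Li} or \cite{CRST}, nothing is divided out.

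One would like to remove the symbol $\flat$, at least for torsion-free stabilizers. When $X$ and $Y$ are points, this is the C*-superrigidity problem for torsion-free groups raised in \cite{IPV}. Curda, Hua and Slutsky \cite{CHS} have just found the first counterexamples. These are non-amenable free products. We give what are, to our knowledge, the first amenable ones: the C*-algebra of the torsion-free metabelian group $\Bbbk \rtimes \Bbbk_{>0}$ does not depend on the number field $\Bbbk \subseteq \Rz$ (Theorem~\ref{axb}). As in \cite{CHS}, classification theory makes a K-theoretically trivial piece invisible. In our case that piece is an ideal isomorphic to the Razak--Jacelon algebra.

Finally, one might hope to extend \cite{CRST} to well-behaved non-abelian isotropy groups, such as the Heisenberg group, which is C*-superrigid \cite{ER}. We show that this is impossible. If $K$ is elementary amenable, contains a non-abelian free group, or is linear, then reconstruction holds for all groupoids whose isotropy groups embed into $K$ if and only if $K$ is torsion-free abelian (Corollary~\ref{dichotomy}). Many of our examples are partial systems satisfying (iii) but not even (i). We have not proved this dichotomy for every countable group. Remark~\ref{open} describes the remaining case.

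\section{Partial actions, essential stabilizers and diagonal-preserving isomorphisms}

All groups are countable and discrete. Unit spaces are second countable, locally compact and Hausdorff. We use the notation of \cite{Li}: in a partial system $G \act X$, the element $g$ acts as a homeomorphism $U_{g^{-1}} \to U_g$, and $G_x = \{g : x \in U_{g^{-1}}\}$. We identify $A = C_0(X) \rtimes_r G$ with $C^*_r(\cG)$, where $\cG = G \ltimes X$ \cite[Proposition~2.2]{Li}. Elements of $A$ are then continuous functions on $\cG$, and $f\delta_g$ is the function $(g,x) \mapsto f(g.x)$.

The \emph{essential stabilizer} $K_x$ is the group of all $g \in G_x$ which fix a neighbourhood of $x$ pointwise. A finitely generated subgroup of $K_x$ is contained in $K_{x'}$ for all $x'$ near $x$.

\begin{definition}
For an amenable group $K$, let $N(K)$ be the set of elements having a positive power in $[K,K]$. For a non-amenable group $K$, let $N(K) = K$. Put $K^\flat = K/N(K)$, and let $\cG^\flat$ be the quotient of $\cG$ by $\{(k,x) : k \in N(K_x)\}$.
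\end{definition}

The group $N(K)$ is the union of the groups $N(L)$ over the finitely generated $L \leq K$. Hence we are dividing by an open normal subgroupoid. So $\cG^\flat$ is an \'etale groupoid, possibly non-Hausdorff, and the images of the open sets $\{g\} \times V$ form a basis of its topology.

Let $B$ be the commutant of $C_0(X)$ in $A$. It consists of the functions vanishing off the isotropy, or equivalently off its interior $\{(k,x) : k \in K_x\}$. The norm formula in the next lemma is due to Christensen and Neshveyev \cite{CN}. We include a proof.

\begin{lemma}\label{fibre}
For $x \in X$, restriction to $K_x \times \{x\}$ defines a surjective $*$-homomorphism $B \to C^*_r(K_x)$, $b \mapsto b_x$. We have $\norm{b_x} = \lim \norm{dbd}$, where $d \in C_c(X)$, $0 \leq d \leq 1$, $d(x) = 1$, and the support of $d$ shrinks to $x$.
\end{lemma}

\begin{proof}
Let $S = \{g \in G_x : g.x = x\}$. Compressing the regular representation on $\ell^2 G_x$ to $\ell^2 S$ gives a contraction $E\colon A \to C^*_r(S)$ with $E(\sum_g f_g \delta_g) = \sum_{g \in S} f_g(x) \lambda_g$. As $E(dad) = E(a)$, we have $\norm{E(a)} \leq \norm{dad}$.

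Let $a = \sum_g f_g \delta_g$ be a finite sum with $f_g \in C_c(U_g)$. As the support of $d$ shrinks, $dad - \sum_{g \in S} f_g(x)\, d\delta_g d$ tends to $0$. In the regular representation on $\ell^2 G_y \subseteq \ell^2 G$, the last sum acts as $M (\sum_{g \in S} f_g(x) \lambda_g) M$, where $M$ multiplies by $h \mapsto d(h.y)$ on $G_y$ and by $0$ elsewhere. So its norm is at most $\norm{E(a)}$. Thus $\lim \norm{dad} = \norm{E(a)}$, and by density this holds for all $a \in A$.

The subspace $\ell^2 S$ is invariant under $B$, so $E$ is multiplicative on $B$. For $b \in B$, the Fourier coefficients of $E(b)$ vanish off $K_x$, so $E(b) \in C^*_r(K_x)$. Finally, $\lambda_k = E(f\delta_k)$ for $k \in K_x$, if $f(x) = 1$ and $k$ fixes a neighbourhood of the support of $f$ pointwise.
\end{proof}

In particular, the quotient $B_x \cong C^*_r(K_x)$ of $B$ depends only on the pair $(A,C_0(X))$ and on $x$. Also, $x \mapsto \norm{b_x}$ is upper semicontinuous, and every character of $B$ factors through some $B_x$.

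The algebra $C^*_r(K_x)$ has a character if and only if $K_x$ is amenable. In that case its character space is the dual of $K_x/[K_x,K_x]$, and the connected components are the cosets of $\Sigma_x = \widehat{K_x^\flat}$. If $K_x$ is not amenable, put $\Sigma_x = \emptyset$. An invertible $u \in B_x$ has a class $[u]$ in the group $[\Sigma_x,\Cz^\times]$ of homotopy classes of maps. By \cite[Theorem~8.57]{HM}, $k \mapsto [\lambda_k]$ induces an isomorphism
\begin{equation}\label{vk}
K_x^\flat \cong [\Sigma_x,\Cz^\times].
\end{equation}
(Both sides are trivial if $\Sigma_x = \emptyset$.)

\begin{lemma}\label{nearby}
Let $b \in B$. The set of $x$ such that $b_x$ is invertible and $[b_x] = 1$ is open.
\end{lemma}

\begin{proof}
Let $x$ be in this set. Invertibility persists near $x$ by upper semicontinuity. Since $B \to C(\Sigma_x)$ is onto, there is $h \in B$ such that $b' = b \exp(-h)$ equals $1$ on $\Sigma_x$. It suffices to show that $|b' - 1| < 1$ on $\Sigma_{x'}$ for all $x'$ near $x$.

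Otherwise there are $x_i \to x$ and $\chi_i \in \Sigma_{x_i}$ with $|\chi_i(b') - 1| \geq 1$. We may assume that $\chi_i$ converges weak$^*$ to some $\chi$. Then $\chi$ is a character of $B_x$, so $K_x$ is amenable. Each $k \in N(K_x)$ lies in $N(K_{x_i})$ for large $i$, so $\chi(\lambda_k) = 1$. Hence $\chi \in \Sigma_x$ and $\chi(b') = 1$, a contradiction.
\end{proof}

Recall from \cite{Ren} that a normalizer $n$ of $C_0(X)$ induces a partial homeomorphism $\alpha_n$ with domain $\{n^*n > 0\}$. It satisfies $(n^*dn)(x) = d(\alpha_n(x))\,(n^*n)(x)$ for $d \in C_0(X)$.

\begin{lemma}\label{germ}
If $n(g,x) \neq 0$, then $\alpha_n$ and $g$ agree near $x$. For every $x$ in the domain of $\alpha_n$ there is such a $g$.
\end{lemma}

\begin{proof}
We have $(n^*dn)(x) = \sum_{g \in G_x} |n(g,x)|^2 d(g.x)$ for all $d$, and $(n^*n)(x) = \sum_{g \in G_x} |n(g,x)|^2$. So $n(g,x) \neq 0$ forces $g.x = \alpha_n(x)$. Now use that $n(g,x) \neq 0$ is an open condition on $x$.
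\end{proof}

\begin{theorem}\label{main}
Let $G \act X$ and $H \act Y$ be arbitrary partial systems. Let $\Phi\colon C_0(X) \rtimes_r G \to C_0(Y) \rtimes_r H$ be an isomorphism with $\Phi(C_0(X)) = C_0(Y)$. Then the induced homeomorphism $X \cong Y$ extends to an isomorphism of topological groupoids $(G \ltimes X)^\flat \cong (H \ltimes Y)^\flat$.
\end{theorem}

\begin{proof}
We adapt the extended Weyl groupoid of \cite{BCW,CRST}, testing homotopy on a single component of the character space of each $B_x$.

Use $\Phi$ to identify the two algebras and the two spaces. Let $\cH = H \ltimes X$, with essential stabilizers $L_x$. By Lemma~\ref{fibre}, $C^*_r(K_x) \cong B_x \cong C^*_r(L_x)$. In particular $K_x$ is amenable if and only if $L_x$ is. Throughout, $\Sigma_x$ is defined by means of $G$. If it is non-empty, it is a component of the character space of $C^*_r(L_x)$, hence a coset of $\widehat{L_x^\flat}$. Translating this coset multiplies each function $\lambda_l$ by a constant. So in all cases $l \mapsto [\lambda_l]$ induces an isomorphism
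\begin{equation}\label{vk2}
L_x^\flat \cong [\Sigma_x,\Cz^\times].
\end{equation}

For $\gamma = (g,x) \in \cG$, choose $n_\gamma = f\delta_g$, where $f \in C_c(U_g)$ equals $1$ near $g.x$. Choose $m_\eta$ for $\eta = (h,x) \in \cH$ in the same way. Suppose that $g$ and $h$ agree near $x$. By Lemma~\ref{germ}, $m_\eta^* n_\gamma d \in B$ whenever $d \in C_c(X)$ has small support and equals $1$ near $x$. The element
\[
u(\eta,\gamma) = (m_\eta^* n_\gamma d)_x \in B_x
\]
is unitary and does not depend on the choices. Write $\gamma \sim \eta$ if $g$ and $h$ agree near $x$ and $[u(\eta,\gamma)] = 1$.

Given $\gamma$, apply Lemma~\ref{germ} to $\cH$ and the normalizer $n_\gamma$. It shows that the $\eta$ with the same germ as $\gamma$ form a coset of $L_x$. The same holds with $\cG$ and $\cH$ interchanged. Moreover,
\[
u(\eta l,\gamma k) = \lambda_l^*\, u(\eta,\gamma)\, \lambda_k \qquad (k \in K_x,\ l \in L_x).
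\]
By \eqref{vk} and \eqref{vk2}, the relation $\sim$ therefore descends to the graph of a bijection $\Theta\colon \cG^\flat \to \cH^\flat$, which is the identity on $X$.

Let $\gamma_i \sim \eta_i$ for $i = 1,2$, where $\gamma_2 = (g,x)$ and $\gamma_1$ has source $g.x$. Write $n_i$, $m_i$ for the chosen normalizers. Since $n_2 n_2^* = 1$ near $g.x$, we have
\[
(m_1 m_2)^* (n_1 n_2)\, d = (m_2^* n_2) \cdot n_2^* (m_1^* n_1) n_2\, d
\]
for $d$ supported near $x$. Thus $u(\eta_1\eta_2,\gamma_1\gamma_2) = u(\eta_2,\gamma_2)\, c(u(\eta_1,\gamma_1))$, where $c\colon C^*_r(K_{g.x}) \to C^*_r(K_x)$ is induced by $k \mapsto g^{-1}kg$. This isomorphism matches $\Sigma_x$ with $\Sigma_{g.x}$. Hence $\gamma_1\gamma_2 \sim \eta_1\eta_2$, and $\Theta$ is multiplicative.

Finally, if $(g,x) \sim (h,x)$, then $(g,x') \sim (h,x')$ for all $x'$ near $x$, by Lemma~\ref{nearby}. So $\Theta$ is a homeomorphism.
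\end{proof}

\begin{corollary}
If the essential stabilizers of $G \act X$ are torsion-free abelian, then {\rm (ii)} and {\rm (iii)} are equivalent for every partial system $H \act Y$.
\end{corollary}

\begin{proof}
Assume (iii). Then $C^*_r(L_x) \cong C^*_r(K_x)$ is commutative with connected spectrum, so $L_x$ is torsion-free abelian. Hence $\cG^\flat = \cG$ and $\cH^\flat = \cH$.
\end{proof}

Thus Theorem~\ref{main} generalizes the implication (iii) $\Rightarrow$ (ii) of \cite[Theorem~2.7]{Li}, and of \cite[Theorem~3.3]{CRST} for partial systems.

\section{Examples: $ax+b$-groups of real number fields}

Let $\Bbbk \subseteq \Rz$ be a field of finite degree $r$ over $\Qz$. Let $\Gamma = \Bbbk_{>0}$, a free abelian group of countably infinite rank, and put $G_\Bbbk = \Bbbk \rtimes \Gamma$. This group is torsion-free and metabelian.

Let $Y$ be the dual $\widehat{\Bbbk}$ of the additive group with the trivial character removed, and let $m$ be the Haar probability measure on $\widehat{\Bbbk}$. The action $(\gamma x)(t) = x(\gamma t)$ of $\Gamma$ is free on $Y$, because $(\gamma - 1)\Bbbk = \Bbbk$ for $\gamma \neq 1$. Writing $C^*(G_\Bbbk) = C(\widehat{\Bbbk}) \rtimes \Gamma$, we get an extension
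\begin{equation}\label{ext}
0 \to I \to C^*(G_\Bbbk) \to C^*(\Gamma) \to 0, \qquad I = C_0(Y) \rtimes \Gamma .
\end{equation}
It splits, and it is essential because $Y$ is dense in $\widehat{\Bbbk}$.

\subsection{The ideal}

We will use two standard facts about free actions of abelian groups. Ideals of the crossed product correspond to invariant open sets \cite{Sie}. Densely defined lower semicontinuous traces correspond to invariant Radon measures.

\begin{lemma}\label{simple}
$I$ is simple. Up to scalars it has exactly one non-zero densely defined lower semicontinuous trace, and this trace is bounded.
\end{lemma}

\begin{proof}
We average the multiplicative action over additive F{\o}lner sets, an idea used in \cite{BM}. Let $(F_n)$ be a F{\o}lner sequence for $(\Bbbk,+)$. After translating, we may assume $F_n \subseteq \Gamma$. For $x \in Y$ and $0 \neq t \in \Bbbk$, the character $\gamma \mapsto x(\gamma t)$ of $\Bbbk$ is non-trivial, so its averages over $F_n$ tend to $0$. By Stone--Weierstrass,
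\[
\frac{1}{|F_n|} \sum_{\gamma \in F_n} f(\gamma x) \to m(f) \qquad (f \in C(\widehat{\Bbbk}),\ x \in Y).
\]
Hence $\Gamma \act Y$ is minimal. Let $\mu$ be an invariant Radon measure on $Y$, and let $0 \leq f \in C_c(Y)$ be non-zero. Fatou's lemma gives $\mu(Y)\, m(f) \leq \mu(f) < \infty$. So $\mu$ is finite, and dominated convergence gives $\mu = \mu(Y)\, m$.
\end{proof}

\begin{lemma}\label{kth}
$I$ satisfies the UCT, and $K_*(I) = 0$.
\end{lemma}

\begin{proof}
The group $\Bbbk$ is a direct limit of finitely generated free abelian groups, so $K_*(C^*(\Bbbk))$ is naturally the exterior algebra $\Lambda^* \Bbbk$. Thus $K_*(C_0(Y)) = \bigoplus_{j \geq 1} \Lambda^j \Bbbk$, which is a $\Qz$-vector space.

Let $p$ be a rational prime unramified in $\Bbbk$. A valuation above $p$ gives a splitting $\Gamma = \langle p \rangle \times \Gamma'$. The element $p$ acts on $\Lambda^j \Bbbk$ by the scalar $p^{\pm j} \neq 1$. By the Pimsner--Voiculescu sequence, $K_*(C_0(Y) \rtimes \langle p \rangle) = 0$. We obtain $I$ from this algebra by further crossed products by $\Zz$ and an inductive limit. These operations preserve both the UCT and the vanishing of K-theory.
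\end{proof}

The main difficulty is regularity, since $Y$ is not compact and $\Gamma$ has infinite rank. Fix a prime $p$ which splits completely in $\Bbbk$. Let $a$ range over the squarefree multiples of $p$ with at least two prime factors. Let $R_a = \mathcal O_\Bbbk[1/a]$ and $\Gamma_a = R_a^\times \cap \Gamma$. The groups $\Gamma_a$ are finitely generated, and $\Gamma$ is their directed union.

\begin{lemma}\label{rec}
Every neighbourhood of a point $x \in Y$ contains $\gamma x$ for some $1 \neq \gamma \in \Gamma_a$.
\end{lemma}

\begin{proof}
We use Berend's theorem \cite[Theorem~II.1]{Ber}. Let $\Delta$ be a commutative semigroup of $r \times r$ matrices over $\Zz[1/a]$, acting on the dual of $\Zz[1/a]^r$. Then every infinite closed invariant set is the whole dual, provided that:
\begin{enumerate}
\item for some $\sigma \in \Delta$, all $\sigma^n$ with $n \geq 1$ have irreducible characteristic polynomial over $\Qz$;
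\item for every place $v$ of $\Qz$ which is infinite or divides $a$, and every common eigenvector over $\overline{\Qz_v}$, some element of $\Delta$ has an eigenvalue of absolute value greater than $1$ on that vector;
\item $\Delta$ contains two multiplicatively independent elements.
\end{enumerate}
These conditions hold for $\Gamma_a$ acting on $R_a \cong \Zz[1/a]^r$. For (2), use $a$ and $1/a$. For (3), use two primes dividing $a$. For (1), let $\sigma$ be a positive generator of a non-trivial principal power of a prime $\mathfrak p$ above $p$. Then $\sigma^n$ has non-zero valuation only at $\mathfrak p$. As $p$ splits completely, $\sigma^n$ lies in no proper subfield.

A basic neighbourhood of $x$ depends only on the restriction of characters to some $M = N^{-1} R_a \cong R_a$, where $N$ is a positive integer. The $\Gamma_a$-orbit of $x|_M$ is finite or dense in $\widehat M$. In the first case some $\gamma \neq 1$ fixes $x|_M$. In the second case the claim holds because $\widehat M$ has no isolated points.
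\end{proof}

Let $\cW$ be the Razak--Jacelon algebra.

\begin{proposition}\label{W}
$I \cong \cW$.
\end{proposition}

\begin{proof}
Put $I_a = C_0(Y) \rtimes \Gamma_a$. The space $Y$ has finite covering dimension. Actions of finitely generated virtually nilpotent groups on such spaces have crossed products of finite nuclear dimension \cite{HW}. So $I_a$ has finite nuclear dimension.

A simple subquotient of $I_a$ has the form $C_0(Z) \rtimes \Gamma_a$, where $Z \subseteq Y$ is locally closed, invariant and minimal. If it were elementary, then $Z$ would be discrete, contradicting Lemma~\ref{rec}. It is not purely infinite either. Indeed, the action on $Z$ is cocompact and abelian groups are supramenable, so $Z$ carries a non-zero invariant Radon measure \cite{KMR}.

A C*-algebra of finite nuclear dimension with no elementary and no simple purely infinite subquotients is $(M,N)$-pure for some $M$ and $N$ \cite[Theorem~3.1]{RT}. Every $(M,N)$-pure C*-algebra is pure, that is, its Cuntz semigroup is almost unperforated and almost divisible \cite{APTV}. Hence each $I_a$ is pure. Pureness passes to inductive limits, by continuity of the Cuntz semigroup \cite{CEI}. Therefore $I$ is pure and has locally finite nuclear dimension.

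By Lemmas~\ref{simple} and \ref{kth}, $I$ is simple, has a faithful tracial state and has $K_0(I) = 0$. So it is stably projectionless. A simple, separable, stably finite, pure C*-algebra with locally finite nuclear dimension is $\cZ$-stable (\cite[Theorem~8.5]{Tik}, \cite[Theorem~7.1]{RT}). Being simple, separable, nuclear and $\cZ$-stable, $I$ has finite nuclear dimension \cite{CE}.

By \cite{EGLN}, simple, separable, stably projectionless, KK-contractible C*-algebras of finite nuclear dimension are classified by their cone of traces together with the norm function on it. The algebra $I$ is KK-contractible by Lemma~\ref{kth}, and it has the same invariant as $\cW$ by Lemma~\ref{simple}.
\end{proof}

\subsection{The extension}

We need the following result of Lin and Ng \cite[Theorem~1.1(7)]{LN}. Let $C$ be a separable nuclear C*-algebra which satisfies the UCT and embeds into $\cW$. Assume that every faithful tracial state of $C$ vanishes on $K_0(C)$. Then all split essential extensions $0 \to \cW \to E \to C \to 0$ are unitarily equivalent. In particular, the algebras $E$ are all isomorphic.

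\begin{theorem}\label{axb}
For all number fields $\Bbbk, \Bbbk' \subseteq \Rz$, we have $C^*_r(G_\Bbbk) \cong C^*_r(G_{\Bbbk'})$. If $\Bbbk$ and $\Bbbk'$ are not isomorphic, then neither are the torsion-free metabelian groups $G_\Bbbk$ and $G_{\Bbbk'}$.
\end{theorem}

\begin{proof}
Let $J_\Bbbk$ be the kernel of the trivial representation, so that $C^*_r(G_\Bbbk) = C^*(G_\Bbbk)$ is the unitization of $J_\Bbbk$. We have $\widehat\Gamma \cong \Tz^\infty$. So \eqref{ext} and Proposition~\ref{W} give a split essential extension
\[
0 \to \cW \to J_\Bbbk \to C \to 0, \qquad C = C_0(\Tz^\infty \setminus \{1\}).
\]
Since $\Tz^\infty$ is connected, every tracial state of $C$ vanishes on $K_0(C)$. By the Hahn--Mazurkiewicz theorem there is a continuous surjection $[0,1] \to \Tz^\infty$, and we may assume it sends $0$ to $1$. It embeds $C$ into $C_0(0,1]$. The latter embeds into $\cW$, because $\cW$ has no non-zero projections, so that each positive element of norm one has spectrum $[0,1]$. The theorem of Lin and Ng now gives $J_\Bbbk \cong J_{\Bbbk'}$.

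The commutator subgroup of $G_\Bbbk$ is $(\Bbbk,+)$. The subring of its endomorphism ring generated by the conjugation action of $G_\Bbbk$ is the field $\Bbbk$. This proves the second claim.
\end{proof}

For example, $\Qz \rtimes \Qz_{>0}$ and $\Qz(\sqrt2) \rtimes \Qz(\sqrt2)_{>0}$ have isomorphic C*-algebras. Note that $G_\Bbbk^\flat = \Gamma$. So for these groups acting on a point, the C*-algebra retains no information beyond what Theorem~\ref{main} recovers.

\section{Non-abelian isotropy}

Let us say that \emph{reconstruction holds over $K$} if the following is true. Whenever $\cG$ and $\cH$ are second countable, locally compact, Hausdorff \'etale groupoids all of whose isotropy groups embed into $K$, and some isomorphism $C^*_r(\cG) \cong C^*_r(\cH)$ maps $C_0(\cG^{(0)})$ onto $C_0(\cH^{(0)})$, then $\cG \cong \cH$. This property passes to subgroups of $K$.

For a unital C*-algebra $A$, let $\pi(A)$ be the group of connected components of its unitary group, or equivalently of its group of invertible elements. Call $k \in K$ \emph{null} if $\lambda_k$ is trivial in $\pi(C^*_r(K))$. An element which is null in a subgroup is null in $K$. We write $[a,b] = aba^{-1}b^{-1}$.

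\subsection{Two constructions}

\begin{proposition}\label{interval}
Suppose that $K$ has a null element $k \neq e$. Then there are two partial actions of $K \times \Zz/2$ on $X = [0,1] \times \{0,1\}$, with all stabilizers trivial or isomorphic to $K$, which satisfy {\rm (iii)} but not {\rm (i)}.
\end{proposition}

\begin{proof}
Let $K$ act trivially on $X$, and let $\Zz/2$ exchange the two intervals. Write $(t,g,i,j)$ for the arrow of this global action from $(t,j)$ to $(t,i)$ with $K$-component $g$. For $c \in \{e,k\}$, let $\cG_c$ consist of all arrows with $0 < t < 1$, together with the arrows $(0,e,i,j)$ and $(1,c^{i-j},i,j)$. This is an open subgroupoid containing $X$, so it is the transformation groupoid of a partial action. With $w_c = \diag(1,\lambda_c)$, we have
\[
C^*_r(\cG_c) = \{F \in C([0,1],M_2(C^*_r(K))) : F(0) \in M_2(\Cz),\ F(1) \in w_c M_2(\Cz) w_c^*\}.
\]
Let $(v_t)$ be a path of unitaries from $1$ to $\lambda_k$. Conjugation by $\diag(1,v_t)$ maps $C^*_r(\cG_e)$ onto $C^*_r(\cG_k)$ and fixes $C(X)$.

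In the first system, the generator $\tau$ of $\Zz/2$ is defined everywhere and has no fixed point. A continuous orbit equivalence to the second system would give a homeomorphism $\varphi$ and a continuous map $a\colon X \to K \times \Zz/2$ with $\varphi(\tau.x) = a(x).\varphi(x)$. The map $a$ is constant on the connected set $\varphi^{-1}([0,1] \times \{0\})$. So for some $g \in K$, we would have $(t,g,1,0) \in \cG_k$ for all $t$. At the two endpoints this gives $g = e$ and $g = k$, which is impossible.
\end{proof}

Let $\Heis = \langle a,b \rangle$ be the integer Heisenberg group, with centre generated by $z = [a,b]$.

\begin{proposition}\label{heis}
Reconstruction does not hold over $\Heis$.
\end{proposition}

\begin{proof}
Let $A = C^*(\Heis)$. Let $\sigma$ be the automorphism with $\sigma(a) = a$ and $\sigma(b) = b^{-1}$, so that $\sigma(z) = z^{-1}$. Writing $g = a^i b^j z^l$, we see that $g = z\sigma(g)$ would force $j = 0$ and $2l = 1$. So this equation has no solution in $\Heis$. We claim that it has a solution in $\pi(A)$.

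Let $\beta$ be the automorphism of $A$ with $\beta(a) = -a$ and $\beta(b) = -b^{-1}$. It differs from $\sigma$ by a gauge automorphism, so both act in the same way on $\pi(A)$. Put
\[
P = a + a^*, \quad Q = b + b^*, \quad R = i(a - a^*)(b - b^*), \quad S = P + Q + \tfrac12 (R + R^*).
\]
Then $S = S^*$ and $\beta(S) = -S$. View $A$ as a $C(\Tz)$-algebra by means of $z$. In the fibre at $z = -1$, the elements $P$, $Q$, $R$ are self-adjoint and pairwise anticommute. There $P^2$ and $Q^2$ are central, and
\[
S^2 = P^2 + Q^2 + (4 - P^2)(4 - Q^2) \geq 4 .
\]
Hence $S$ is invertible in the restriction $A_J$ of $A$ to a small closed arc $J$ centred at $-1$. Its positive spectral projection $p \in A_J$ satisfies $\beta(p) = 1 - p$.

Let $h\colon J \to [0,1]$ be an orientation-preserving homeomorphism with $h(\bar\zeta) = 1 - h(\zeta)$. The unitary $\exp(2\pi i\, h(z) p)$ equals $1$ at the endpoints of $J$, so it extends by $1$ to a unitary $V \in A$. Over $J$ we have
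\[
\beta(V) = \exp\big(2\pi i (1 - h(z))(1 - p)\big) = \exp\big(-2\pi i\, h(z)(1 - p)\big).
\]
Thus $V\beta(V)^*$ equals $\exp(2\pi i\, h(z))$ over $J$ and $1$ elsewhere. This is a function of $z$ of degree one, so it is homotopic to $z$. Therefore there is a path of unitaries $(v_t)$ with $v_0 = z\sigma(V)$ and $v_1 = V$, as claimed.

Now consider the product of $\Heis$ with the pair groupoid on $\{0,1\}$. For $c \in \{e,z\}$, it has the automorphism $\sigma_c(g,i,j) = (c^i \sigma(g) c^{-j},i,j)$. Let $\cG_c$ be the mapping torus, in which $(1,\gamma)$ is identified with $(0,\sigma_c(\gamma))$. This is a Hausdorff \'etale groupoid over two circles, and all its isotropy groups are isomorphic to $\Heis$. With $w_c = \diag(1,c)$,
\[
C^*_r(\cG_c) = \{F \in C([0,1],M_2(A)) : F(0) = w_c\, \sigma(F(1))\, w_c^*\}.
\]
Conjugation by $\diag(1,v_t)$ maps $C^*_r(\cG_e)$ onto $C^*_r(\cG_z)$ and fixes the diagonal.

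The source map of $\cG_e$ has a continuous section which avoids the isotropy, given by $(e,1,0)$ and $(e,0,1)$. Such a section for $\cG_z$ would give an element $g$ with $g = z\sigma(g)$. So $\cG_e \not\cong \cG_z$.
\end{proof}

\subsection{Null commutators}

\begin{lemma}\label{comm}
Let $u$ and $v$ be unitaries in a unital C*-algebra $A$. Suppose there are $s,t \in \Tz$ such that no state maps $u$ to $s$ and $v$ to $t$. Then $u$ and $v$ commute in $\pi(A)$.
\end{lemma}

\begin{proof}
We may assume $s = t = 1$. No state vanishes on the element $T = (u-1)^*(u-1) + (v-1)^*(v-1)$, so $T \geq 3\delta^2$ for some $\delta > 0$. Choose a continuous $\rho\colon \Tz \to [0,1]$ which is supported in $\{|\zeta - 1| \leq \delta\}$ and equals $1$ on an arc. Choose $f\colon \Tz \to \Tz$ of degree one which equals $1$ outside that arc. Put
\[
p = \rho(u), \quad q = \rho(v), \quad x = f(u) - 1, \quad y = f(v) - 1 .
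\]
Then $px = x = xp$ and $qy = y = yq$. Also, $u$ is homotopic to $1 + x$, and $v$ to $1 + y$.

For $\tau \in [0,1]$, let $a_\tau = 1 - \tau q$ and $q_\tau = 1 - a_\tau^2$. We claim that $\norm{p q_\tau} < 1$. Otherwise, since $p$ and $q_\tau$ are positive contractions, a faithful representation contains unit vectors $\xi_n$ with $q_\tau \xi_n - \xi_n \to 0$ and $p\xi_n - \xi_n \to 0$. Both $p$ and $q_\tau$ are given by functions supported in $\{|\zeta - 1| \leq \delta\}$. So $\limsup \langle T\xi_n,\xi_n \rangle \leq 2\delta^2$, which is a contradiction.

Put $b_\tau = (1 - pq_\tau)^{-1} p\, a_\tau$. From $p(1 - q_\tau)x = (1 - pq_\tau)x$ we get $b_\tau a_\tau x = x$, and likewise $b_\tau a_\tau x^* = x^*$. Since $1 + x$ is unitary, $1 + a_\tau x b_\tau$ is invertible with inverse $1 + a_\tau x^* b_\tau$. This path of invertible elements starts at $1 + x$. Its endpoint commutes with $1 + y$, because $a_1 y = y a_1 = 0$.
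\end{proof}

\begin{lemma}\label{wreath}
Let $a,b \in K$ be such that the elements $b^j a b^{-j}$, $j \in \Zz$, commute with each other. Then $[b,[b,a]]$ is null.
\end{lemma}

\begin{proof}
The group $\langle a,b \rangle$ is a quotient of the amenable group $\Zz \wr \Zz$. So it suffices to work in $C^*(\Zz \wr \Zz) = C(\Omega) \rtimes \Zz$, where $\Omega = \Tz^\Zz$. Let $a_j$ be the coordinate functions, and let $u$ be the canonical unitary, with $u a_j u^* = a_{j+1}$. We must show that $u$ and $y = a_1 a_0^{-1}$ commute up to homotopy.

Let $s \in \Tz$ have infinite order. The set $\Omega_s = \{\omega : \omega_{j+1} = s\omega_j \text{ for all } j\}$ is a circle, on which the shift is an irrational rotation. Choose a continuous $\theta\colon \Omega \to [0,\pi/4]$ which is non-zero at some point of $\Omega_s$, and whose support is so small that $\theta' = u\theta u^*$ satisfies $\theta\theta' = 0$. Then $(u\theta - \theta u^*)^2 = -(\theta + \theta')^2$, and therefore
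\[
w := \exp(u\theta - \theta u^*) = \cos(\theta + \theta') + u \sin\theta - (\sin\theta)\, u^* .
\]
The unitary $w^* y$ is homotopic to $y$. By Lemma~\ref{comm}, it suffices to show that no state maps $u$ to $1$ and $w^* y$ to $s$.

Suppose there is such a state, with GNS vector $\xi$. Then $u\xi = \xi$ and
\[
y\xi = s\, w\xi = s\, F\xi, \qquad F = \cos(\theta + \theta') + \sin\theta' - \sin\theta .
\]
The state restricts to a shift-invariant probability measure $\mu$ on $\Omega$, and $y = sF$ holds $\mu$-almost everywhere. We have $|y| = 1$ and $F \geq 0$, so $F = 1$ and $y = s$ almost everywhere. By invariance, $\mu$ is concentrated on $\Omega_s$, so it is Lebesgue measure on this circle. Hence $\mu(\{\theta > 0\}) > 0$. But $F = \cos\theta - \sin\theta < 1$ on $\{\theta > 0\}$, a contradiction.
\end{proof}

\subsection{The dichotomy}

\begin{theorem}\label{fail}
Reconstruction does not hold over $K$ in each of the following cases:
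\begin{enumerate}
\item[(a)] $K$ is not torsion-free;
\item[(b)] $K$ contains non-commuting elements $a$, $b$ such that $\langle a,b \rangle$ is non-amenable or does not surject onto $\Zz^2$;
\item[(c)] $K$ has a non-abelian elementary amenable subgroup.
\end{enumerate}
In cases {\rm (a)} and {\rm (b)}, and in case {\rm (c)} if $\Heis$ does not embed into $K$, the counterexamples can be chosen to be partial systems which satisfy {\rm (iii)} but not {\rm (i)}.
\end{theorem}

\begin{proof}
By Propositions~\ref{interval} and \ref{heis}, we may assume that $e$ is the only null element of $K$. We must show that (a) and (b) fail, and that (c) fails unless $K$ contains $\Heis$.

A unitary with finite spectrum is homotopic to $1$, so $K$ is torsion-free. Let $a,b \in K$ be non-commuting. By Lemma~\ref{comm}, for all $s,t \in \Tz$ there is a state on $C^*_r(\langle a,b \rangle)$ mapping $\lambda_a$ to $s$ and $\lambda_b$ to $t$. These unitaries lie in its multiplicative domain, so the state is a character. Hence $\langle a,b \rangle$ is amenable, and its abelianization is freely generated by $a$ and $b$. So (b) fails.

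Now assume that $K$ does not contain $\Heis$. We claim:
\begin{itemize}
\item[($*$)] An element $b \in K$ which normalizes an abelian subgroup $M \leq K$ centralizes $M$.
\end{itemize}
Indeed, for $a \in M$, the commutator $[b,a]$ lies in $M$, so it commutes with $a$. By Lemma~\ref{wreath} it also commutes with $b$. If it were non-trivial, it would have infinite order. The surjection $\Heis \to \langle a,b \rangle$ would then be injective on the centre, hence injective. This proves ($*$).

Let $\mathcal Y$ be the class of groups $Q$ such that every subgroup $L \leq K$ which is a central extension of $Q$ is abelian. Finite groups lie in $\mathcal Y$: by Schur's theorem $[L,L]$ is finite, hence trivial. Abelian groups lie in $\mathcal Y$: for $g \in L$, the subgroup generated by $g$ and the centre of $L$ is abelian and normal, hence central by ($*$). Clearly $\mathcal Y$ is closed under directed unions.

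It is also closed under extensions. Suppose that $Q_1$ and $Q/Q_1$ lie in $\mathcal Y$. The preimage of $Q_1$ in $L$ is abelian and normal, hence central by ($*$). So $L$ is a central extension of $Q/Q_1$, and is abelian.

Elementary amenable groups are obtained from finite and abelian groups by extensions and directed unions alone \cite{Chou}. So they all lie in $\mathcal Y$, and (c) fails.
\end{proof}

\begin{corollary}\label{dichotomy}
Let $K$ be elementary amenable, or contain a non-abelian free group, or be linear over a field. Then reconstruction holds over $K$ if and only if $K$ is torsion-free abelian.
\end{corollary}

\begin{proof}
The ``if'' part is \cite[Theorem~3.3]{CRST}, and the ``only if'' part follows from Theorem~\ref{fail}. For linear groups, note that by the Tits alternative they either contain a non-abelian free group or are locally virtually solvable.
\end{proof}

Within these classes, this shows that the hypothesis of \cite{CRST} cannot be weakened by admitting further isotropy groups.

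\begin{remark}\label{open}
Theorem~\ref{fail} leaves open the case of a non-abelian torsion-free group in which every elementary amenable subgroup is abelian, and every non-abelian two-generator subgroup is amenable with abelianization $\Zz^2$. We know of no such group, but we cannot exclude that one exists. We also do not know whether Proposition~\ref{heis} has an analogue for partial systems, or whether there are finitely generated amenable groups as in Theorem~\ref{axb}.
\end{remark}

\end{document}
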